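# The Optimal Error Tradeoff in Quantum Mixedness Testing without Entanglement

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider testing, from $n$ copies and without entangled measurements, whether a $d$-dimensional quantum state is maximally mixed or $\varepsilon$-far from it in trace norm. If each copy is measured once, the required number of copies is known to be of order $d^{3/2}/\varepsilon^2$. This leaves open the constant, and also the power of protocols that measure copies partially and return to them later. We settle both questions. For protocols of local operations and classical communication with any number of rounds, and for $\varepsilon\le1$, the optimal tradeoff between the error probabilities as $d\to\infty$ is $Q^{-1}(p_{\rm FA})+Q^{-1}(p_{\rm MD})=n\varepsilon^2/(\sqrt2\,d^{3/2})$. A similar formula holds for $1<\varepsilon<2$. The optimum is attained, for all $\varepsilon$ simultaneously, by counting collisions in one random basis. Thus interaction does not improve even the leading constant. We also show that in every dimension, every separable test satisfies $1-p_{\rm FA}-p_{\rm MD}\le 3n\varepsilon^2/d^{3/2}$ for $\varepsilon\le 1$.

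## I. INTRODUCTION

In mixedness testing we are given $n$ copies of an unknown state $\rho$ on $\mathbb C^d$, and must decide between

$$\mathcal H_0:\rho=I/d,\qquad \mathcal H_1:\|\rho-I/d\|_1\ge\varepsilon. \tag{1}$$

This is the quantum counterpart of uniformity testing, and the basic case of state certification. With joint measurements on all copies, $\Theta(d/\varepsilon^2)$ copies are necessary and sufficient [1], [2]. Without them, a natural procedure is the *random-basis collision test*: draw one Haar-random orthonormal basis, measure every copy in it, and reject $\mathcal H_0$ if too many pairs of outcomes coincide. This procedure uses $O(d^{3/2}/\varepsilon^2)$ copies. Answering questions of Wright [3] and of Bubeck, Chen and Li [4], Chen, Huang, Li and Liu [5] proved that this order is optimal among adaptive protocols that measure and discard the copies one after another.

Two questions remain:

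- Can adaptivity save a constant factor? The bounds of [5] allow this, and do not determine the optimal error probabilities.
- Is entanglement really what is needed to beat $d^{3/2}$? A general protocol of local operations and classical communication (LOCC) may measure one copy weakly, measure others, and come back to the first. To our knowledge, the best lower bound available for such protocols was the $\Omega(d/\varepsilon^2)$ that holds for all measurements.

We next describe the criterion and the asymptotic regime in which we answer them.

### A. Optimality Criterion

We fix the false-alarm probability $p_{\rm FA}$ and minimize the worst missed-detection probability $p_{\rm MD}$ over $\mathcal H_1$. Since $\varepsilon$ is rarely known, we ask for one test that is asymptotically minimax for all $\varepsilon$ at once. This is a version of the *asymptotically universal minimax* (AUMM) criterion, which Bell and Kochman [6] introduced for classical models.

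### B. Asymptotics

We let $d\to\infty$ and approximate the error probabilities up to an additive $o(1)$. Our main result is that the collision test is AUMM among all LOCC tests, with the tradeoff

$$Q^{-1}(p_{\rm FA})+Q^{-1}(p_{\rm MD})=\mathcal E, \tag{2}$$

where $Q$ is the standard normal tail function and $\mathcal E$ is the limit of

$$\mathcal E_d=\frac{n\,\chi(\varepsilon)}{\sqrt2\,d^{3/2}},\qquad 
\chi(\varepsilon)=\begin{cases}\varepsilon^2,&0<\varepsilon\le1,\\ \varepsilon/(2-\varepsilon),&1\le\varepsilon<2.\end{cases} \tag{3}$$

For the converse we place a rotation-invariant prior on the alternatives and differentiate the average power with respect to the signal strength. Integration by parts on the unitary group expresses the derivative as the correlation of the test with a sum over *pairs* of copies. For an LOCC test this sum is a martingale. We show that its quadratic variation is asymptotically no larger than for a fixed basis. The resulting differential inequality integrates to (2).

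### C. Further Results

A variance bound for the same pair sum holds for all *separable* measurements, a class strictly larger than LOCC [7]. It gives a short, non-asymptotic proof that these too need $\Omega(d^{3/2}/\varepsilon^2)$ copies. It also gives bounds for low-rank alternatives and for certifying other states.

### D. Related Work

The non-adaptive rate, and an $\Omega(d^{4/3}/\varepsilon^2)$ adaptive bound, are due to [4]. The closest work is [5]. It uses a Gaussian prior and controls the likelihood ratio along the order in which the copies are consumed. Other measurement models include fixed measurements [8], non-adaptive measurements on a few copies at a time [9], and Pauli measurements [10]. These works concern orders of growth.

For the related problem of purity testing, the $\Omega(\sqrt d)$ bound of [11] has been extended beyond one-pass protocols. Following Harrow [12], Akresh and Beckey [13] proved it for measurements with positive partial transposes (PPT). For classical uniformity testing, sharp constants are studied in [14]–[16].

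Several ingredients of our proof have precedents. The prior is the rotated version of Paninski's construction [17] that is used in [1], [4]. The identity (5) below also underlies the Gill–Massar information bound for separable measurements [18]. Gaussian integration by parts appears in [5], as a recursion for the likelihood ratio. The last step of the converse is in the spirit of martingale proofs of Gaussian isoperimetry [19].

### E. Paper Organization

Section II defines the tests and the criterion. Section III treats separable tests, and Section IV states the main result for LOCC tests. Section V derives copy complexities and discusses what remains open. The proofs of the lemmas are in the appendices.

## II. DEFINITIONS AND PRELIMINARIES

### A. Basic Notation

We write $\|X\|_p$ for the Schatten $p$-norm and $\preceq$ for the positive semidefinite order. Let $J(b)$ be the standard normal density at $Q^{-1}(b)$, with $J(0)=J(1)=0$. The symbols $o_p$ and $O_p$ denote orders in probability. The quadratic variation of a continuous martingale $X$ is $\langle X\rangle$. Logarithms are natural.

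### B. Tests and Error Probabilities

*Definition 1:* A *separable test* $R$ consists of a finite measurement

$$\sum_z E_{z,1}\otimes\cdots\otimes E_{z,n}=I^{\otimes n},$$

with nonzero factors $E_{z,i}\succeq0$, and of probabilities $\varphi(z)\in[0,1]$ of deciding $\mathcal H_1$. Under $\rho$, the outcome $z$ has probability $p_z=\prod_i\operatorname{tr}(\rho E_{z,i})$.

*Definition 2:* A separable test is an *LOCC test* if its outcomes are the leaves of a finite rooted tree of the following kind. Each node carries a tuple $(E_1,\dots,E_n)$ of nonzero positive semidefinite matrices, and the root carries $(I,\dots,I)$. Each internal node has an index $i$ such that its children agree with it outside coordinate $i$, and their $i$-th entries sum to its $i$-th entry.

Every finite protocol of local instruments, with local ancillas and shared randomness, has this form. The depth of the tree is unrestricted. Splitting each factor by its spectral decomposition preserves both classes, so we assume that every $E_{z,i}$ has rank one.

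Let $p_{\rm FA}(R)$ be the probability of deciding $\mathcal H_1$ under $I/d$. Let $p_{\rm MD}(R;\varepsilon)$ be the supremum of the probability of deciding $\mathcal H_0$ over the alternatives in (1). Both are continuous in the operator $\sum_z\varphi(z)\bigotimes_iE_{z,i}$. Our lower bounds therefore extend to the closures of the two classes, which cover continuous outcomes and unboundedly many rounds [7].

*Definition 3:* The collision test $R^*$ of level $\alpha\in(0,1)$ measures all copies in one Haar-random basis, obtaining $k_1,\dots,k_n$. It decides $\mathcal H_1$ when $\sum_{i<j}1_{\{k_i=k_j\}}$ exceeds its upper $\alpha$-quantile under uniform outcomes, randomizing at the threshold so that $p_{\rm FA}=\alpha$.

By Carathéodory's theorem, a finite mixture of bases gives the same test operator. Thus $R^*$ is an LOCC test.

### C. Universal Minimax Optimality

Fix a sequence $n=n_d$. A sequence $\varepsilon_d>0$ is *regular* if $\sup_d\varepsilon_d<2$ and $\mathcal E_d\to\mathcal E\in(0,\infty)$. This allows $\varepsilon_d\to0$ at any rate. It implies $n\ge c\,d^{3/2}$ for some $c>0$ and all large $d$.

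*Definition 4:* A sequence of tests has *asymptotic level* $\alpha$ if $\limsup p_{\rm FA}\le\alpha$. Such a sequence $R_d$ is *AUMM* within a class of tests if

$$\limsup_{d\to\infty}\big[p_{\rm MD}(R_d;\varepsilon_d)-p_{\rm MD}(R_d';\varepsilon_d)\big]\le0$$

for every regular $\varepsilon_d$ and every sequence $R_d'$ in the class with asymptotic level $\alpha$.

## III. A NON-ASYMPTOTIC BOUND FOR SEPARABLE TESTS

### A. A Rotation-Invariant Prior

Let $\Pi$ be a Haar-random projector of rank $r$, where $1\le r<d$. Put $\Pi^\perp=I-\Pi$, $\gamma=r/d$, and

$$D=\Pi-\gamma I,\qquad \rho_t=\frac{I+tD}{d},\qquad 0\le t\le 1/\gamma. \tag{4}$$

Then $\rho_t$ is a state, and $\|\rho_t-I/d\|_1=2t\gamma(1-\gamma)$.

Fix a separable test. Let $\mathbb E$ denote expectation over $\Pi$ and over the outcome $z$ under $\rho_t$. The average power $b(t)=\mathbb E\varphi$ is a polynomial in $t$, with $b(0)=p_{\rm FA}$. For $t<1/\gamma$ define

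$$W_i=\frac{E_{z,i}}{\operatorname{tr}((I+tD)E_{z,i})},\qquad A_i=W_i-\frac Id,\qquad M=\sum_iA_i,\qquad M_i=M-A_i.$$

The $W_i$ may be strongly dependent. Nevertheless, for every set $\mathcal S$ of indices,

$$\mathbb E\Big[\bigotimes_{i\in\mathcal S}W_i\,\Big|\,\Pi\Big]
=d^{-|\mathcal S|}\sum_z\prod_{i\notin\mathcal S}\operatorname{tr}(\rho_tE_{z,i})\bigotimes_{i\in\mathcal S}E_{z,i}
=(I/d)^{\otimes|\mathcal S|}, \tag{5}$$

because the measurement operators sum to the identity. Thus, given $\Pi$, *the mean of an expression that is affine in each $W_i$ separately is obtained by substituting $W_i=I/d$*.

### B. The Slope of the Power

For Hermitian $X,Y$ let

$$\Gamma(X,Y)=\operatorname{Re}\operatorname{tr}(\Pi X\Pi^\perp Y),\qquad Z=\sum_{i\ne j}\Gamma(A_i,A_j).$$

The form $\Gamma$ is symmetric, $\Gamma(I,Y)=0$, and $|\Gamma(X,Y)|\le\|X\|_2\|Y\|_2$. The following three lemmas are proven in Appendix A.

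*Lemma 1:* For $0\le t<1/\gamma$, we have $b'(t)=\dfrac td\,\mathbb E[\varphi Z]$.

*Lemma 2:* Let $\Phi$ be a symmetric bilinear map from Hermitian matrices to a real inner-product space, possibly depending on $\Pi$. Then

$$\mathbb E\Big\|\sum_{i\ne j}\Phi(A_i,A_j)\Big\|^2\le4\sum_i\mathbb E\|\Phi(A_i,M_i)\|^2.$$

*Lemma 3:* For $0\le t<1/\gamma$,

$$|b'(t)|\le\frac{n}{d^{3/2}}\cdot\frac{t}{1+t(1-\gamma)}.$$

*Theorem 1:* For all $d\ge2$, $n\ge1$ and $0<\varepsilon\le1$, every separable test satisfies

$$1-p_{\rm FA}-p_{\rm MD}\le\frac{3n\varepsilon^2}{d^{3/2}}.$$

*Proof:* Take $r=\lfloor d/2\rfloor$, so that $1/3\le\gamma\le1/2$, and let $t_*=\varepsilon/(2\gamma(1-\gamma))$. Then $t_*\le1/\gamma$, $t_*\le9\varepsilon/4$, and $\|\rho_{t_*}-I/d\|_1=\varepsilon$. By Lemma 3,

$$1-p_{\rm MD}-p_{\rm FA}\le b(t_*)-b(0)\le\frac{nt_*^2}{2d^{3/2}}\le\frac{3n\varepsilon^2}{d^{3/2}}. \tag{6}$$

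∎

## IV. AUMM PERFORMANCE OF LOCC TESTS

### A. Main Result

*Theorem 2:* For every $\alpha\in(0,1)$, the collision test is AUMM among LOCC tests. For every regular sequence $\varepsilon_d$, the minimax missed-detection probability of LOCC tests of level $\alpha$ converges to

$$Q\big(\mathcal E-Q^{-1}(\alpha)\big). \tag{7}$$

The theorem combines the next two lemmas, proven in Appendices B and C.

*Lemma 4 (Achievability):* For regular $\varepsilon_d$, $\limsup p_{\rm MD}(R^*;\varepsilon_d)$ is at most (7).

*Lemma 5 (Lower bound):* For regular $\varepsilon_d$ and LOCC tests $R_d$ of asymptotic level $\alpha$, $\liminf p_{\rm MD}(R_d;\varepsilon_d)$ is at least (7).

The proof of Lemma 5 first replaces $Z$ by $\gamma(1-\gamma)S$, where

$$S=\sum_{i\ne j}\operatorname{tr}(A_iA_j). \tag{8}$$

It then represents $S$ as the endpoint of a continuous martingale with quadratic variation at most $(2+o_p(1))n^2/d$.

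### B. An Example

*Example 1:* Measure all copies in one basis, and let $t=0$. Then $W_i$ is the projector onto the observed basis vector, and

$$S=2\sum_{i<j}\big(1_{\{k_i=k_j\}}-1/d\big),\qquad \mathbb ES^2=\frac{2n(n-1)}d\Big(1-\frac1d\Big).$$

So (8) extends the collision count to arbitrary separable measurements, and the constant $2$ in the bound on its quadratic variation cannot be improved.

## V. THE COPIES–DIMENSION TRADEOFF

### A. Exact Copy Complexity

The minimax error is nonincreasing in $n$, so Theorem 2 can be inverted.

*Corollary 1:* Fix $\alpha,\beta>0$ with $\alpha+\beta<1$, and let $\sup_d\varepsilon_d<2$. The least number of copies for which an LOCC test achieves $p_{\rm FA}\le\alpha$ and $p_{\rm MD}\le\beta$ is

$$(\sqrt2+o(1))\big(Q^{-1}(\alpha)+Q^{-1}(\beta)\big)\frac{d^{3/2}}{\chi(\varepsilon_d)}.$$

For $\alpha=\beta=0.05$ and $\varepsilon\le1$, this is about $4.65\,d^{3/2}/\varepsilon^2$.

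### B. Other Alternatives and Other Null States

*Corollary 2:* Let $r\le d/2$. A separable test of $I/d$ against all states $\Pi/r$ of rank $r$ satisfies $1-p_{\rm FA}-p_{\rm MD}\le2n/(r\sqrt d)$.

*Proof:* We have $\rho_{d/r}=\Pi/r$, and Lemma 3 gives $|b'|\le2n/d^{3/2}$. ∎

For $r=1$ the order of this bound is already known [11], [13].

*Corollary 3:* Let $\sigma$ be a state with eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$. If $m\ge2$ and $0<\varepsilon\le m\lambda_m$, then a separable test of $\rho=\sigma$ against $\|\rho-\sigma\|_1\ge\varepsilon$ satisfies

$$1-p_{\rm FA}-p_{\rm MD}\le\frac{3n\varepsilon^2}{\lambda_m m^{5/2}}.$$

*Proof:* Put $q=m\lambda_m$. Write $\sigma=qI_m/m+(1-q)\tau$, where $I_m$ projects onto the top $m$ eigenvectors and $\tau$ is a state. Use the alternatives $q\rho'+(1-q)\tau$, where $\rho'$ follows the prior of Theorem 1 in dimension $m$ at distance $\varepsilon/q$.

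Under both hypotheses, each copy is independently replaced by $\tau$ with probability $1-q$. Given which $\nu$ copies are not replaced, the test is a separable test on those copies. By (6), its average power exceeds its level by at most $3\nu(\varepsilon/q)^2/m^{3/2}$. Averaging, with $\mathbb E\nu=nq$, gives the claim. ∎

### C. Discussion: Beyond LOCC

Theorem 1 determines the order of the separable copy complexity, but not its constant. The tree structure enters our proof only through the martingale of Lemma 8. We do not know whether a separable test can beat the curve (2). PPT tests need not have product outcomes, and our argument does not apply to them. Finally, Theorem 2 excludes $\varepsilon_d\to2$. That regime includes pure alternatives, for which the number of collisions stays bounded and is not approximately normal.

## APPENDIX A
## PROOFS FOR SECTION III

Let $\{H_a\}$ be an orthonormal basis of the Hermitian $d\times d$ matrices. It satisfies

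$$\sum_aH_aXH_a=\operatorname{tr}(X)I,\qquad \sum_a\operatorname{tr}(H_aX)\operatorname{tr}(H_aY)=\operatorname{tr}(XY).$$

For smooth $f$, let $\partial_af(\Pi)=\frac{d}{ds}f(e^{\mathrm isH_a}\Pi e^{-\mathrm isH_a})|_{s=0}$. By invariance, $\partial_af$ has Haar mean zero. Since $\partial_aD=\mathrm i[H_a,D]=\mathrm i(\Pi^\perp H_a\Pi-\Pi H_a\Pi^\perp)$ and $\operatorname{tr}D=0$, the two identities give, for Hermitian $X,Y$,

$$\sum_a\partial_a^2D=-2dD,\qquad \sum_a\operatorname{tr}(X\partial_aD)\operatorname{tr}(Y\partial_aD)=2\Gamma(X,Y), \tag{9}$$

$$\sum_a(\partial_aD)X(\partial_aD)=\operatorname{tr}(\Pi X)\Pi^\perp+\operatorname{tr}(\Pi^\perp X)\Pi. \tag{10}$$

### A. Proof of Lemma 1

Each factor of $p_z$ is affine in $tD$, so $\partial_tp_z=p_z\sum_i\operatorname{tr}(W_iD)$. By the product rule and (9),

$$\sum_a\partial_a^2p_z=p_z\Big[-2dt\sum_i\operatorname{tr}(W_iD)+2t^2\sum_{i\ne j}\Gamma(W_i,W_j)\Big]=-2dt\,\partial_tp_z+2t^2p_zZ.$$

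The left side has Haar mean zero. Multiplying by $\varphi(z)$ and summing over $z$ proves the claim for $t>0$. The case $t=0$ follows by continuity. ∎

### B. Proof of Lemma 2

Write $\Phi_{ij}=\Phi(A_i,A_j)$ and expand the square. Terms with four distinct indices have mean zero by (5). The remaining terms sum to

$$4\sum_{i,j,k\text{ distinct}}\Phi_{ij}\cdot\Phi_{ik}+2\sum_{i\ne j}\|\Phi_{ij}\|^2
=4\sum_i\|\Phi(A_i,M_i)\|^2-2\sum_{i\ne j}\|\Phi_{ij}\|^2.$$

Dropping the last sum proves the lemma. ∎

### C. Proof of Lemma 3

Let $\kappa=1+t(1-\gamma)$ and write $W_i=v_iv_i^\dagger$. Since $v_i^\dagger(I+tD)v_i=1$ and $I+tD\succeq\kappa\Pi$, we have $\|\Pi v_i\|^2\le1/\kappa$. Put $\Xi_i=\sum_{j\ne i}\Pi W_j\Pi^\perp$. Then $\Gamma(A_i,M_i)=\operatorname{Re}\,v_i^\dagger\Pi\,\Xi_iv_i$, and the Cauchy–Schwarz inequality gives

$$\Gamma(A_i,M_i)^2\le\frac1\kappa\|\Xi_iv_i\|^2=\frac1\kappa\sum_{j,k\ne i}\operatorname{tr}(W_i\Pi^\perp W_j\Pi W_k\Pi^\perp).$$

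By (5), the terms with $j\ne k$ have mean zero. For $j=k$ we use $W_j\Pi W_j\preceq W_j/\kappa$ and then (5) again:

$$\mathbb E\,\Gamma(A_i,M_i)^2\le\frac{n-1}{\kappa^2}\cdot\frac{d-r}{d^2}\le\frac n{\kappa^2d}.$$

Lemma 2 yields $\mathbb EZ^2\le4n^2/(\kappa^2d)$. Also $\mathbb EZ=0$ by (5). Hence

$$|\mathbb E[\varphi Z]|=|\mathbb E[(\varphi-\tfrac12)Z]|\le\frac n{\kappa\sqrt d},$$

and Lemma 1 completes the proof. ∎

## APPENDIX B
## PROOF OF LEMMA 4

Take any sequence of alternatives $\rho=\rho_d$. Put $\Delta=\rho-I/d$, $\delta=\|\Delta\|_2$ and $\theta=n\delta^2/\sqrt{2d}$. Passing to a subsequence, we assume that $\theta\to\theta_\infty\in[0,\infty]$. It suffices to show that $\theta_\infty\ge\mathcal E$ and that the power tends to $Q(Q^{-1}(\alpha)-\theta_\infty)$.

### A. From the Trace Norm to the 2-Norm

Suppose that $\Delta$ has $gd$ positive eigenvalues. Its positive and negative parts each have trace at least $\varepsilon/2$. Its eigenvalues are at least $-1/d$, so $g\le1-\varepsilon/2$. By the Cauchy–Schwarz inequality,

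$$d\delta^2\ge\frac{\varepsilon^2}4\Big(\frac1g+\frac1{1-g}\Big)=\frac{\varepsilon^2}{4g(1-g)}\ge\chi(\varepsilon). \tag{11}$$

The last step is an equality at $g=\min\{1/2,1-\varepsilon/2\}$. Thus $\theta\ge\mathcal E_d$.

### B. The Random Basis

Let $\Delta'$ be the matrix of $\Delta$ in the random basis, and let $\Lambda$ be its diagonal part. The outcomes are i.i.d. with law $q_k=1/d+\Delta'_{kk}$. Put $h=\sum_k(q_k-1/d)^2=\|\Lambda\|_2^2$. The moments of a uniform unit vector give

$$\mathbb Eh=\frac{\delta^2}{d+1},\qquad 
\mathbb E(\Delta'_{kk})^4=\frac{3\delta^4+6\operatorname{tr}\Delta^4}{d(d+1)(d+2)(d+3)},\qquad
\mathbb E\big((\Delta'^2)_{kk}\big)^2=\frac{\delta^4+\operatorname{tr}\Delta^4}{d(d+1)}.$$

We use the Poincaré inequality on $U(d)$: $\operatorname{Var}f\le(C/d)\,\mathbb E\|\nabla f\|^2$ in the Hilbert–Schmidt metric, with $C$ universal [20, Ch. 5]. Here

$$\|\nabla h\|^2=4\|[\Lambda,\Delta']\|_2^2\le16\sum_k(\Delta'_{kk})^2(\Delta'^2)_{kk}.$$

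By the Cauchy–Schwarz inequality its mean is $O(\delta^4/d^2)$. Thus $\operatorname{Var}h=O(\delta^4/d^3)$, and

$$dh=\delta^2(1+o_p(1)). \tag{12}$$

We may therefore condition on a sequence of bases along which (12) holds with $o(1)$.

### C. The Collision Count

Let $s^2=\binom n2/d$, $\Omega=\operatorname{diag}(q)-qq^T$ and $K(k,l)=(e_k-q)^T(e_l-q)$, where $e_k$ are the standard unit vectors. Then

$$\frac1s\sum_{i<j}\big(1_{\{k_i=k_j\}}-1/d\big)=\mu+U_1+U_2,$$

where $\mu=\binom n2h/s=\theta(1+o(1))$ and

$$U_1=\frac{n-1}s\sum_i(q_{k_i}-\|q\|^2),\qquad U_2=\frac1s\sum_{i<j}K(k_i,k_j).$$

Both $U_1$ and $U_2$ are centered. Since $\max_kq_k\le1/d+\sqrt h$,

$$\operatorname{Var}U_1\le\frac{n^3h}{s^2}\Big(\frac1d+\sqrt h\Big)\le C\mu\big(d^{-1/2}+\sqrt{dh}\big),\qquad 
\operatorname{Var}U_2=d\operatorname{tr}\Omega^2\le1+dh.$$

Suppose first that $\theta_\infty<\infty$. Since $n\ge cd^{3/2}$, we have $dh\to0$. Consequently $U_1=o_p(1)$, $\max_kq_k^2=o(1/d)$ and $d\operatorname{tr}\Omega^2\to1$.

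Hall's theorem [21, Thm. 1] states that a degenerate U-statistic with an $n$-dependent symmetric kernel $K$, divided by its standard deviation, is asymptotically standard normal if

$$\frac{\mathbb E\tilde K(k_1,k_2)^2+n^{-1}\mathbb EK(k_1,k_2)^4}{(\mathbb EK(k_1,k_2)^2)^2}\to0,\qquad \tilde K(k,l)=\mathbb E[K(k_1,k)K(k_1,l)].$$

Here $\mathbb EK^2=\operatorname{tr}\Omega^2$, $\mathbb E\tilde K^2=\operatorname{tr}\Omega^4$ and $|K|\le2$. The ratio is at most $(\max_kq_k^2+4/n)/\operatorname{tr}\Omega^2$, which tends to zero. So the normalized count converges in law to $\mathcal N(\theta_\infty,1)$.

The same argument with $h=0$ shows that the normalized threshold tends to $Q^{-1}(\alpha)$. This gives the claimed power. If $\theta_\infty=\infty$, then $dh\le1+o(1)$, the variance is $O(\mu)$, and the power tends to one by Chebyshev's inequality. ∎

## APPENDIX C
## PROOF OF LEMMA 5

Use the prior (4) with

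$$r=\big\lfloor d\min\{1/2,1-\varepsilon/2\}\big\rfloor,\qquad t_*=\frac{\varepsilon}{2\gamma(1-\gamma)}\le\frac1\gamma.$$

Then $\|\rho_{t_*}-I/d\|_1=\varepsilon$. For large $d$, $\gamma$ is bounded away from zero and $nt_*^2=O(d^{3/2})$.

Fix $\eta\in(0,1)$, and let $t=t_d$ be any sequence in $[0,(1-\eta)t_*]$. Constants $C$ may depend on $\eta$ and on the regular sequence, but not on $d$, $t$ or the test. Put $N=n/d$, so that

$$N\ge c\sqrt d,\qquad t\le C,\qquad t\sqrt N\le Cd^{1/4}. \tag{13}$$

Let $w_i=\operatorname{tr}W_i$, $y_i=\operatorname{tr}(W_iD)$ and $B_i=W_i/\eta+I/d^2$. Since $I+tD\succeq\eta I$ and $W_i$ has rank one,

$$w_i=1-ty_i\le1/\eta,\qquad W_i^2=w_iW_i\preceq B_i,\qquad A_i^2\preceq B_i. \tag{14}$$

We use three lemmas. The first two hold for all separable tests.

*Lemma 6:* For any Hermitian $L=L(\Pi)$ with $\|L\|_\infty\le1$,

$$\mathbb E\|M\|_2^2\le Cn,\qquad \mathbb E\operatorname{tr}(LB_iLM_i^2)\le CN,$$

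$$\mathbb ES^2+\mathbb E\Big\|\sum_iB_i\Big\|_2^2+\mathbb E\|M\|_4^4\le CnN.$$

*Lemma 7:* We have

$$\big|\mathbb E[\varphi(Z-\gamma(1-\gamma)S)]\big|+\mathbb E\sum_iy_i^2\le Cnd^{-3/4}.$$

*Lemma 8:* For LOCC tests, on an extended probability space, $S$ is the terminal value of a bounded continuous martingale that starts at zero and satisfies $\langle S\rangle\le(2+o_p(1))\,nN$.

### A. Derivation of Lemma 5

Let $X$ be the martingale of Lemma 8 divided by $\sqrt{2nN}$, and let $m$ be its terminal time. Let $\tau$ be the first time that $\langle X\rangle$ reaches $1$, or $m$ if it never does. For every $a>0$, stopping and Chebyshev's inequality give

$$P(|X_m-X_\tau|>a)\le P(\langle X\rangle_m>1+a^3)+a.$$

Thus $X_m-X_\tau\to0$ in probability. It is bounded in $L^2$ by Lemma 6, so it also tends to zero in $L^1$.

Let $\xi'$ be an independent standard normal variable, and put $\xi=X_\tau+\sqrt{1-\langle X\rangle_\tau}\,\xi'$. The process $\exp(\mathrm i\lambda X+\lambda^2\langle X\rangle/2)$, stopped at $\tau$, is a bounded martingale. Hence $\mathbb Ee^{\mathrm i\lambda\xi}=e^{-\lambda^2/2}$, and $\xi$ is standard normal.

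Among $[0,1]$-valued $\varphi$ with mean $b$, the quantity $\mathbb E[\varphi\xi]$ is maximized by $1_{\{\xi>Q^{-1}(b)\}}$. Therefore

$$\mathbb E[\varphi X_m]=\mathbb E[\varphi\xi]+o(1)\le J(b(t))+o(1).$$

Define

$$e(t)=\frac{n\,t^2\gamma(1-\gamma)}{\sqrt2\,d^{3/2}},\qquad\text{so that}\qquad e'(t)=\frac td\gamma(1-\gamma)\sqrt{2nN}.$$

By the equality case of (11), $e(t_*)\to\mathcal E$. Since $nd^{-3/4}=o(\sqrt{nN})$, Lemmas 1 and 7 give

$$b'(t)\le e'(t)\big[J(b(t))+o(1)\big]. \tag{15}$$

The sequence $t_d$ was arbitrary, so (15) is uniform on $[0,(1-\eta)t_*]$.

Compare $b$ with $\bar b(t)=Q\big(Q^{-1}(\alpha)-\eta-(1+\eta)e(t)\big)$. This function satisfies $\bar b'=(1+\eta)e'J(\bar b)$, and $J(\bar b)$ is bounded away from zero. For large $d$ we have $b(0)<\bar b(0)$. At a first meeting point $t>0$, (15) would give $b'<\bar b'$, which is impossible. So $b\le\bar b$ on $[0,(1-\eta)t_*]$.

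By Lemma 3, $b$ increases by at most $\eta nt_*^2/d^{3/2}$ on the remaining interval. This is $O(\eta)$, with a constant independent of $\eta$. Letting $d\to\infty$ and then $\eta\to0$,

$$\limsup b(t_*)\le Q\big(Q^{-1}(\alpha)-\mathcal E\big).$$

Since $p_{\rm MD}\ge1-b(t_*)$, Lemma 5 follows. ∎

### B. Proof of Lemma 6

The matrix $B_i$ is affine in $W_i$, and is at most $(C/d)I$ at $W_i=I/d$. In the next two bounds, (5) removes the cross terms and (14) bounds the squares:

$$\mathbb E\|M\|_2^2\le\sum_i\mathbb E\operatorname{tr}B_i\le Cn,\qquad
\mathbb E\operatorname{tr}(LB_iLM_i^2)\le\sum_{j\ne i}\mathbb E\operatorname{tr}(LB_iLB_j)\le CN.$$

The first bound also holds for $M_i$. Next,

$$(\operatorname{tr}A_iM_i)^2\le2\operatorname{tr}(W_i^2M_i^2)+2\|M_i\|_2^2/d.$$

This has mean at most $CN$, so $\mathbb ES^2\le CnN$ by Lemma 2.

Since $\sum_iW_i=M+NI$ and $\|NI\|_2^2=nN$, we get $\mathbb E\|\sum_iB_i\|_2^2\le CnN$.

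Finally, $\|M\|_4^4=\|M^2\|_2^2$ and $M^2=\sum_iA_i^2+\sum_{i\ne j}A_iA_j$. The first sum lies between $0$ and $\sum_iB_i$. For the second, apply Lemma 2 with $\Phi(X,Y)=(XY+YX)/2$, and use $\|\Phi(A_i,M_i)\|_2^2\le\operatorname{tr}(B_iM_i^2)$. ∎

### C. Proof of Lemma 7

Differentiation at fixed $z$ gives

$$\partial_ap_z=t\,p_z\operatorname{tr}(M\partial_aD),\qquad \partial_aW_i=-t\operatorname{tr}(W_i\partial_aD)\,W_i.$$

Let $G=G(z,\Pi)$ be Hermitian and smooth in $\Pi$. Substituting $D=-\frac1{2d}\sum_a\partial_a^2D$, integrating by parts and using (9),

$$\mathbb E\operatorname{tr}(DG)=\frac td\,\mathbb E\,\Gamma(G,M)+\frac1{2d}\,\mathbb E\sum_a\operatorname{tr}(\partial_aD\,\partial_aG). \tag{16}$$

We apply (16) twice. We will use the fact that $-Y\preceq X\preceq Y$ implies $\|X\|_2\le\|Y\|_2$, because $\operatorname{tr}((Y-X)(Y+X))\ge0$.

*First application.* Let $L=(1-2\gamma)I-D$, so that $\|L\|_\infty\le1$. Substituting $\Pi=\gamma I+D$ in $\Gamma$ gives

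$$Z-\gamma(1-\gamma)S=\operatorname{tr}(DG_1),\qquad G_1=\sum_{i\ne j}A_iLA_j=MLM-\sum_iA_iLA_i.$$

We have $\|G_1\|_2\le\|M\|_4^2+\|\sum_iB_i\|_2$. By Lemma 6, $\mathbb E|\Gamma(G_1,M)|\le Cn\sqrt N$. By (9) and (10),

$$\sum_a\operatorname{tr}(\partial_aD\,\partial_aG_1)
=-2t\sum_i\Gamma(W_i,\,W_iLM_i+M_iLW_i)-2\sum_{i\ne j}\operatorname{tr}(\Pi A_i)\operatorname{tr}(\Pi^\perp A_j).$$

Since $\|W_iLM_i\|_2^2\le\operatorname{tr}(LB_iLM_i^2)$, the first term has mean absolute value at most $Ctn\sqrt N$. The second is at most $2|\operatorname{tr}(\Pi M)\operatorname{tr}(\Pi^\perp M)|+Cn$ in absolute value. By (5), each of these two traces is a sum of $n$ bounded, centered, uncorrelated variables. So the second term has mean absolute value at most $Cn$.

Since $\varphi(z)$ does not depend on $\Pi$, (16) with $G=\varphi G_1$ and (13) give

$$|\mathbb E[\varphi\operatorname{tr}(DG_1)]|\le\frac Cd\big(tn\sqrt N+n\big)\le Cnd^{-3/4}.$$

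*Second application.* Let $G_2=\sum_iy_iW_i$. Then $\operatorname{tr}(DG_2)=\sum_iy_i^2$ and $\|G_2\|_2\le C\|\sum_iB_i\|_2$. Moreover,

$$\sum_a\operatorname{tr}(\partial_aD\,\partial_aG_2)=2\sum_i(1-2ty_i)\Gamma(W_i,W_i)\le Cn.$$

Thus (16) gives the same bound for $\mathbb E\sum_iy_i^2$. ∎

### D. Proof of Lemma 8

*1) Interpolation:* Pad the tree with single-child nodes, so that all leaves have depth $m$. At a node with index $i$ and entry $E_i$, the protocol moves to a child with entry $E_i'$ with probability $\operatorname{tr}(\rho_tE_i')/\operatorname{tr}(\rho_tE_i)$. Hence, given $\Pi$, each normalized entry $E_j/\operatorname{tr}((I+tD)E_j)$ is a martingale along the path.

Take a Brownian motion independent of $\Pi$. Generate step $k+1$ from its increment over $[k,k+1]$, by partitioning the real line into intervals of the required probabilities. Let $\mathcal F_u$ be generated by $\Pi$ and the Brownian motion up to time $u$, and put $W_i(u)=\mathbb E[W_i\mid\mathcal F_u]$.

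These are continuous martingales, with $W_i(0)=I/d$, $W_i(u)\succeq0$ and $\operatorname{tr}W_i(u)\le1/\eta$. On each unit interval only one of them moves, so distinct ones have zero covariation. Define $A_i(u)$, $M(u)$, $M_i(u)$ and $S(u)$ from them as before. Then $S(u)$ is a bounded martingale with $S(0)=0$ and

$$dS=2\sum_k\operatorname{tr}(M_k\,dW_k). \tag{17}$$

*2) A potential:* For Hermitian $X,Y$ let

$$g(X,Y)=(\operatorname{tr}XY)^2+\tfrac12\|[X,Y]\|_2^2.$$

This function is symmetric, and is a quadratic form in each argument. If $X$ has rank one, then $g(X,Y)=\operatorname{tr}(X^2Y^2)$. Define

$$F=\sum_ig(W_i,M_i)-\frac12\sum_{i\ne j}g(W_i,W_j).$$

As a function of $W_k$ alone, $F$ is a polynomial of degree two. Its quadratic part is

$$X\mapsto g(X,M_k)+\sum_{i\ne k}g(W_i,X)-\sum_{i\ne k}g(W_i,X)=g(X,M_k)\ge(\operatorname{tr}XM_k)^2.$$

Itô's formula and (17) therefore give

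$$\tfrac14\langle S\rangle_m\le F(m)-F(0)-\Psi(m),\qquad \Psi(u)=\sum_k\int_0^u\operatorname{tr}(\nabla_kF\,dW_k), \tag{18}$$

where $\nabla_k$ is the gradient in $W_k$. Here $F(0)=-n(n-1)/(2d^2)=o(nN)$. It remains to show that $F(m)\le(\frac12+o_p(1))nN$ and $\Psi(m)=o_p(nN)$.

We will use Doob's inequality for the submartingale $\|M(u)\|_4^4$. With Lemma 6 and (13), it gives

$$\sup_u\|M(u)\|_\infty=O_p(N^{1/2}d^{1/4})=O_p(N). \tag{19}$$

*3) The terminal value:* At time $m$, put

$$V=\sum_iW_i^2=NI+M-t\sum_iy_iW_i.$$

For Hermitian $Y$ with $\|Y\|_2=1$,

$$\Big(\sum_iy_i\operatorname{tr}(W_iY)\Big)^2\le\sum_iy_i^2\cdot\sum_iw_i\operatorname{tr}(W_iY^2)\le C\,(N+\|M\|_\infty)\sum_iy_i^2.$$

By (19) and Lemma 7, this is $o_p(nN)$. Since also $\|M\|_2^2=O_p(n)$, we get $\|V-NI\|_2=o_p(\sqrt{nN})$. Consequently

$$\operatorname{tr}V^2=(1+o_p(1))nN,\qquad \operatorname{tr}V=(1+o_p(1))n.$$

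By Lemma 6, $\operatorname{tr}M^2=S+\operatorname{tr}V+O(N)=(1+o_p(1))n$, and hence

$$\operatorname{tr}(VM^2)\le N\operatorname{tr}M^2+\|V-NI\|_2\|M\|_4^2=(1+o_p(1))nN.$$

At time $m$ all $W_i$ have rank one, and $\|W_iM_i\|_2\le\|W_iM\|_2+C$. Therefore

$$F(m)\le\Big(\sqrt{\operatorname{tr}(VM^2)}+C\sqrt n\Big)^2-\frac12\Big(\operatorname{tr}V^2-\sum_iw_i^4\Big)\le\Big(\frac12+o_p(1)\Big)nN.$$

*4) The stochastic integral:* We first show that for every continuous adapted Hermitian process $Y(u)$ with $\|Y(u)\|_\infty\le1$,

$$\mathbb E\Big(\int_0^m\operatorname{tr}(Y\,dW_k)\Big)^2\le\frac2{\eta^2}\log(d+1). \tag{20}$$

The process $\sigma(u)=\eta W_k(u)\oplus(1-\eta\operatorname{tr}W_k(u))$ is a martingale of states on $\mathbb C^{d+1}$. Let $\mathsf H$ denote the von Neumann entropy. The quantum Pinsker inequality states that $\|\sigma'-\sigma\|_1^2\le2\operatorname{tr}\sigma'(\log\sigma'-\log\sigma)$. Together with the martingale property it gives, for $u<u'$,

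$$\eta^2\,\mathbb E\|W_k(u')-W_k(u)\|_1^2\le2\,\mathbb E\big[\mathsf H(\sigma(u))-\mathsf H(\sigma(u'))\big].$$

Over a partition, the right side telescopes to at most $2\log(d+1)$. This proves (20) for Riemann sums, whose terms are orthogonal, and hence for their $L^2$ limit.

Next we bound the gradient. We have $g(X,Y)=\operatorname{tr}(Y\,g_X(Y))$, where

$$g_X(Y)=\operatorname{tr}(XY)X+\tfrac12(X^2Y+YX^2)-XYX.$$

It follows that

$$\nabla_kF=2g_{M_k}(W_k)+2\sum_{i\ne k}g_{W_i}(M-W_k)-2\sum_{i\ne k}\operatorname{tr}(W_iA_i)W_i.$$

The first term has operator norm at most $C\|M_k\|_\infty^2$, and the last at most $C\|\sum_iW_i\|_\infty$. For the middle term, the relations $W_i^2\preceq W_i/\eta$ and $\pm W_iYW_i\preceq\|Y\|_\infty W_i^2$ give

$$\Big\|\sum_{i\ne k}g_{W_i}(Y)\Big\|_\infty\le C\|Y\|_\infty\Big\|\sum_iW_i\Big\|_\infty$$

for every Hermitian $Y$. Hence $\|\nabla_kF\|_\infty\le C(1+\|M\|_\infty)(N+\|M\|_\infty)$.

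Fix $\lambda\ge1$. Let $\tau_\lambda$ be the first time that $\|M\|_\infty$ reaches $\lambda N^{1/2}d^{1/4}$, or $m$ if it never does. Up to that time, $\|\nabla_kF\|_\infty\le C\lambda^2N^{3/2}d^{1/4}$. The $n$ integrals in $\Psi$ are orthogonal, so (20) and optional stopping give

$$\mathbb E\,\Psi(\tau_\lambda)^2\le C\lambda^4nN^3\sqrt d\,\log(d+1)=C\lambda^4(nN)^2\,\frac{\log(d+1)}{\sqrt d}.$$

By (19), $P(\tau_\lambda<m)$ is arbitrarily small for large $\lambda$, uniformly in $d$. Thus $\Psi(m)=o_p(nN)$, and (18) proves the lemma. ∎

## REFERENCES

[1] R. O'Donnell and J. Wright. Quantum spectrum testing. In *STOC*, 2015.

[2] C. Bădescu, R. O'Donnell, and J. Wright. Quantum state certification. In *STOC*, 2019.

[3] J. Wright. *How to learn a quantum state*. PhD thesis, Carnegie Mellon University, 2016.

[4] S. Bubeck, S. Chen, and J. Li. Entanglement is necessary for optimal quantum property testing. In *FOCS*, 2020. arXiv:2004.07869.

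[5] S. Chen, B. Huang, J. Li, and A. Liu. Tight bounds for quantum state certification with incoherent measurements. In *FOCS*, 2022. arXiv:2204.07155.

[6] M. Bell and Y. Kochman. On universality and training in binary hypothesis testing. arXiv preprint, 2020.

[7] E. Chitambar, D. Leung, L. Mančinska, M. Ozols, and A. Winter. Everything you always wanted to know about LOCC (but were afraid to ask). *Comm. Math. Phys.*, 328:303–326, 2014.

[8] Y. Liu and J. Acharya. The role of randomness in quantum state certification with unentangled measurements. In *COLT*, 2024.

[9] C. Wadhwa and S. Chen. Optimal quantum state testing even with limited entanglement. arXiv:2604.07460, 2026.

[10] J. Acharya, A. Dharmavarapu, Y. Liu, and N. Yu. Near-optimal mixedness testing with Pauli measurements. arXiv:2608.18839, 2026.

[11] S. Chen, J. Cotler, H.-Y. Huang, and J. Li. Exponential separations between learning with and without quantum memory. In *FOCS*, 2021.

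[12] A. W. Harrow. Approximate orthogonality of permutation operators, with application to quantum information. *Lett. Math. Phys.*, 114, 2024.

[13] O. Akresh and J. Beckey. Tight bounds for purity and product testing from partial transposition. arXiv:2608.27217, 2026.

[14] S. Gupta and E. Price. Sharp constants in uniformity testing via the Huber statistic. arXiv:2206.10722, 2022.

[15] A. Kipnis. The minimax risk in testing uniformity over large alphabets under missing-ball alternatives. arXiv:2305.18111, 2023.

[16] A. Kipnis. Sharp lower bound on the minimax risk for multinomial uniformity testing via a conditional central limit theorem. arXiv:2607.05223, 2026.

[17] L. Paninski. A coincidence-based test for uniformity given very sparsely sampled discrete data. *IEEE Trans. Inform. Theory*, 54(10):4750–4755, 2008.

[18] R. D. Gill and S. Massar. State estimation for large ensembles. *Phys. Rev. A*, 61:042312, 2000.

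[19] F. Barthe and B. Maurey. Some remarks on isoperimetry of Gaussian type. *Ann. Inst. H. Poincaré Probab. Statist.*, 36(4):419–434, 2000.

[20] E. S. Meckes. *The random matrix theory of the classical compact groups*. Cambridge University Press, 2019.

[21] P. Hall. Central limit theorem for integrated square error of multivariate nonparametric density estimators. *J. Multivariate Anal.*, 14(1):1–16, 1984.
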